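\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Multi-solitons for the Gross--Pitaevskii equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Gross--Pitaevskii equation
$$i\partial_tu+\Delta u=(|u|^2-1)u$$
on $\R^2$, with $|u|\to1$ at infinity. Its slow travelling waves are vortex pairs, which decay like $1/|x|$. Given any number of these waves, with distinct velocities and arbitrary positions, we construct a global solution that converges to their product in $H^1$, at the rate $t^{-1+\delta}$ for every $\delta>0$. No symmetry is imposed, and the relative velocities may be arbitrarily small.
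\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\partial_tu+\Delta u=(|u|^2-1)u,\qquad (t,x)\in\R\times\R^2,
\end{equation}
with $|u|\to1$ as $|x|\to\infty$. It is the basic model for superfluids and Bose--Einstein condensates.

Let $\phi$ be smooth and bounded, with $|\phi|^2-1\in L^2$ and $\nabla\phi\in H^k$ for all $k$. Every datum in $\phi+H^1$ gives a unique global solution with $u-\phi\in C(\R,H^1)$. If the datum is in $\phi+H^2$, then $u-\phi\in C(\R,H^2)\cap C^1(\R,L^2)$. See \cite{Ga,Ge}. The flow conserves the energy and the momentum,
$$E(u)=\int|\nabla u|^2+\frac12(|u|^2-1)^2,\qquad P(u)=\int\im\big((\bar u-1)\nabla u\big).$$
The definition of $P$ on the whole energy space can be found in \cite{CM}.

A \emph{travelling wave} of velocity $v\in\R^2$ is a finite energy solution $U(x-vt)$, so that
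\begin{equation}\label{TW}
-iv\cdot\nabla U+\Delta U=(|U|^2-1)U.
\end{equation}
Such waves were computed by Jones and Roberts \cite{JR} for speeds below the speed of sound $\sqrt2$. They were constructed by B\'ethuel and Saut \cite{BS} for small speeds, and as minimizers of $E$ at fixed momentum in \cite{BGS,CM}. Existence at every subsonic speed is the subject of the recent preprint \cite{GLQW}.

Chiron and Pacherie \cite{CP1,CP2,CP3} proved that the minimizers of large momentum are unique up to symmetries, nondegenerate, and form a smooth branch. We write $U_v$ for the wave of this branch with velocity $v$, normalized by $U_v\to1$ at infinity. It is a \emph{vortex pair}: it has two vortices, of degrees $\pm1$, at distance about $2/|v|$.

In \cite{CP2}, nondegeneracy is presented as a step towards the construction of solutions made of several travelling waves. To our knowledge, no such solution of \eqref{GP} has been obtained in any dimension larger than one.

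\subsection{Main result}
We solve this problem for vortex pairs.

\begin{theorem}[Existence]\label{MT}
There is a universal constant $c_0>0$ with the following property. Let $N\geq2$, let $v_1,\dots,v_N\in\R^2$ be distinct with $0<|v_j|<c_0$, and let $x_1,\dots,x_N\in\R^2$. Set
$$W_0(t,x)=\prod_{j=1}^NU_{v_j}(x-v_jt-x_j).$$
Then \eqref{GP} has a solution $u\in W_0+C(\R,H^1)$ such that, for every $\delta>0$,
\begin{equation}\label{main1}
\|u(t)-W_0(t)\|_{H^1}=O(t^{-1+\delta})\qquad\text{as }t\to+\infty.
\end{equation}
Moreover, there are $y_j(t)=v_jt+x_j+O(t^{-1+\delta})$ such that $W=\prod_jU_{v_j}(\cdot-y_j(t))$ satisfies
\begin{equation}\label{main2}
\|\nabla(u-W)(t)\|_{L^2}+\big\||u(t)|^2-|W(t)|^2\big\|_{L^2}=O(t^{-2+\delta}).
\end{equation}
\end{theorem}

\begin{remark}
The solution carries no radiation: $E(u)=\sum_jE(U_{v_j})$. The earlier results closest to Theorem \ref{MT} are the following.
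\begin{enumerate}
\item In dimension one, solitons converge exponentially fast at infinity and the equation is integrable. Chains of solitons are stable \cite{BGSm}. Berthoumieu \cite{Be} constructs multi-solitons for non-integrable nonlinearities.
\item In the plane, several vortices can be followed for long but finite times in the point vortex limit \cite{CJ,BJS}. Liu and Wei \cite{LiW} construct single travelling waves with many vortices. Small dispersive solutions with prescribed asymptotics are built in \cite{GNT}.
\item For the incompressible Euler equations, D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP} construct two vortex pairs moving in opposite directions. That model has no sound waves, which are the main obstacle here.
\end{enumerate}
\end{remark}

\begin{remark}
We adapt the method used by Lan and Wang \cite{LW} for generalized Benjamin--Ono equations, whose solitons also have algebraic tails. They integrate backward from an approximate multi-soliton with error $O(t^{-2-\delta})$. They control the remainder by an energy whose weights follow the speed of each soliton, and the sign of the derivative of the weights is used in a monotonicity formula.

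The backward construction itself goes back to Merle \cite{Me} and Martel \cite{Ma}. Long range interactions were treated in \cite{KMR}. The idea of playing an explicit loss in the energy estimate against an algebraic rate appears in the work of Martel and Merle \cite{MM} on the wave equation. Our weight is in the spirit of Graf's vector field \cite{Gr}.
\end{remark}

\begin{remark}
Three features of \eqref{GP} require new arguments.
\begin{enumerate}
\item There is no spectral gap. The linearized energy does not control the $L^2$ norm of the remainder, nor its phase near each wave.
\item The error of $W_0$ has size $t^{-2}$, just above what the method allows. In \cite{LW}, such terms are removed by correcting the profile. We keep them in the energy functional, where only their derivative along the motion matters. That derivative is $O(t^{-3})$.
\item The energy estimate has the form $\dot\cF\geq-C\cF/t-\cdots$, and it closes only if $C<4$. The usual momentum density produces a low frequency term that the energy does not control. The hydrodynamic density gives a constant slightly above $4$. We use the first at high frequencies and the second at low frequencies, which gives $C=5/2$.
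\end{enumerate}
\end{remark}

\begin{remark}
The proof applies to any travelling waves of speed at most $1/50$ that satisfy Proposition \ref{P1}. We do not treat faster waves, equal velocities or dimension three, and we do not prove uniqueness of $u$.
\end{remark}

\subsection{Notations}
We set $(a,b)=\re\int a\bar b$, taken componentwise if $a$ is a vector. The dot product of complex vectors is bilinear. We write $\|\cdot\|_p$ for the $L^p$ norm and $\langle x\rangle=(1+|x|^2)^{1/2}$.

For a complex function $\e=f+ig$, let
$$J=\im(\bar\e\nabla\e),\qquad e(\e)=|\nabla\e|^2+2f^2.$$
For a real vector field $a$,
\begin{equation}\label{ibp}
\int a\cdot J=\int2f\,a\cdot\nabla g+(\dv a)fg,\qquad |2f\,a\cdot\nabla g|\leq\frac{|a|}{\sqrt2}\,e(\e).
\end{equation}

The notation $X\lesssim t^{a+}$ means $X\leq C_\nu t^{a+\nu}$ for every $\nu>0$. Constants may depend on $N$, $v_j$, $x_j$ and on the exponent $\alpha$ below, but never on $t$ or on the final time $T$.

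\subsection{Outline of the proof}
In Section \ref{S2} we remove the phase of a travelling wave at infinity. We then prove that the linearized energy is coercive, up to symmetries and momentum.

In Section \ref{S3} we consider the solution equal to $W_0$ at a large time $T$. We write it as a modulated product of waves plus a remainder $\e$, whose equation is Hamiltonian up to modulation terms. The force on each wave is $O(t^{-3})$, and this controls the momentum directions.

In Section \ref{S4} we prove coercivity and monotonicity of a weighted energy, with explicit constants away from the waves. The resulting bounds do not depend on $T$, and we let $T\to\infty$.

\section{Properties of the travelling waves}\label{S2}

\subsection{Known results}
In this section $U=U_v$ and $\eta=|U|^2-1$. The linearized operator is
$$L\varphi=-\Delta\varphi+iv\cdot\nabla\varphi+\eta\varphi+2\re(\bar U\varphi)U.$$

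\begin{proposition}\label{P1}
There is $c_0\in(0,1/50]$ such that the following holds for $0<|v|<c_0$.
\begin{enumerate}
\item \textbf{Decay.} $U$ is smooth and bounded, and $\nabla U\in H^k$ for all $k$. For large $|x|$ we have $U=|U|e^{i\theta}$, with
$$|\theta|\lesssim|x|^{-1},\quad|\eta|+|\nabla\theta|\lesssim|x|^{-2},\quad|\nabla\eta|+|\nabla^2\theta|\lesssim|x|^{-3},\quad|\nabla^2\eta|\lesssim|x|^{-4}.$$
\item \textbf{Minimality.} Let $E_{\min}(p)$ be the infimum of $E$ under the constraint $P\cdot v/|v|=p$, and let $p_v=P(U)\cdot v/|v|$. Then $E(U)=E_{\min}(p_v)$. The function $E_{\min}$ is $C^2$ near $p_v$, and $E_{\min}'(p_v)=|v|$.
\item \textbf{Kernel.} If $L\varphi=0$ and $\int|\nabla\varphi|^2+|\eta||\varphi|^2+\re(\bar U\varphi)^2<\infty$, then $\varphi$ is a real linear combination of $\partial_1U$ and $\partial_2U$.
\end{enumerate}
\end{proposition}

Part (1) holds for all subsonic waves and is due to Gravejat \cite{G1,G2}. Part (3) is proved in \cite{CP2}. For (2), the minimizers of large momentum are the waves of the branch \cite{CP3}. Along the branch, the momentum is a $C^1$ function of the speed with nonzero derivative \cite{CP1,CP2,CP3}, and $E_{\min}'$ is the speed.

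\subsection{Coercivity}
Cut off $\theta$ so that it is a smooth real function on $\R^2$, and set
$$V=e^{-i\theta}U,\qquad Y=e^{-i\theta}\nabla U=\nabla V+iV\nabla\theta,\qquad q=|\nabla\theta|^2-v\cdot\nabla\theta+\eta.$$
Outside a disk, $V=|U|$ is real and \eqref{TW} gives $q=\Delta V/V$. With $\omega=\langle x\rangle^{-1}$, we therefore have
\begin{equation}\label{decay}
\begin{gathered}
|V-1|+|\nabla\theta|+|Y|\lesssim\omega^2,\qquad|\nabla V|+|\nabla^2\theta|+|\nabla Y|\lesssim\omega^3,\\
|\nabla^2V|+|q|\lesssim\omega^4,\qquad|\nabla q|\lesssim\omega^{7/2}.
\end{gathered}
\end{equation}
The last bound follows by interpolation, since all derivatives of $q$ are bounded.

The conjugated operator $\cL=e^{-i\theta}Le^{i\theta}$ is
$$\cL\e=-\Delta\e-i(2\nabla\theta-v)\cdot\nabla\e-i(\Delta\theta)\e+q\e+2\re(\bar V\e)V.$$
The symmetries give $\cL Y=0$ and $\cL(iV)=0$. By \eqref{ibp}, for $\e\in C_c^\infty$ we have $(\cL\e,\e)=Q(\e)=\int\mathfrak q(\e)$, where
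\begin{equation}\label{dens}
\mathfrak q(\e)=|\nabla\e|^2+2f(2\nabla\theta-v)\cdot\nabla g+2(\Delta\theta)fg+q|\e|^2+2\re(\bar V\e)^2.
\end{equation}

Let $X$ be the real Hilbert space of $\e\in H^1_{\rm loc}$ with
$$\|\e\|_X^2=\int e(\e)+\int_{|x|<1}g^2<\infty.$$
In two dimensions $C_c^\infty$ is dense in $X$. Hardy's inequality gives $\|\omega^{1+\nu}g\|_2\lesssim\|\e\|_X$ for every $\nu>0$. Hence $Q$ and the linear map $\ell(\e)=(iY,\e)\in\R^2$ are bounded on $X$. Moreover, $Q-Q_\infty$ is weakly continuous on $X$, where
$$Q_\infty(\e)=\int e(\e)-2f\,v\cdot\nabla g\geq\frac12\int e(\e).$$
We write $Q(\cdot,\cdot)$ for the associated bilinear form.

\begin{lemma}\label{L1}
If $\e\in X$ and $Q(\e,\cdot)=0$, then $\e\in{\rm span}_\R\{iV,Y_1,Y_2\}$.
\end{lemma}

\begin{proof}
Let $c_r$ be the mean of $g$ on $\{r<|x|<2r\}$. Hardy's inequality gives $|c_r|\lesssim r^{1/4}$. Set $\e_r=\e-ic_rV$, so that $Q(\e_r,\cdot)=0$. Let $\chi$ equal $0$ for $|x|<r$ and $1$ for $|x|>2r$, with $|\nabla\chi|\lesssim1/r$. The identity
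$$Q(\chi\e_r)-Q(\e_r,\chi^2\e_r)=\int|\nabla\chi|^2|\e_r|^2$$
holds for test functions, hence on $X$.

For large $r$, \eqref{decay} and Hardy's inequality give $Q(\chi\e_r)\geq\frac14\int e(\chi\e_r)$. Let $G(r)=\int_{|x|>r}e(\e)$. Poincar\'e's inequality on the annulus yields
$$G(2r)\leq C\big(G(r)-G(2r)\big)+Cr^{-3}.$$
Thus $G(r)\lesssim r^{-a}$ for some $a>0$. It follows that $c_{2^k}$ converges geometrically to some $c$, and that $\int\omega^2|g-c|^2<\infty$. Proposition \ref{P1}(3) now applies to $\varphi=e^{i\theta}(\e-icV)$.
\end{proof}

The functions $iV,Y_1,Y_2$ are linearly independent over $\R$. Fix $Z_0,Z_1,Z_2\in C_c^\infty$ forming a dual family for $(\cdot,\cdot)$.

\begin{proposition}\label{P2}
There is $\kappa_0>0$ such that, for all $\e\in X$ with $(\e,Z_1)=(\e,Z_2)=0$,
$$Q(\e)\geq\kappa_0\|\e-i(\e,Z_0)V\|_X^2-\kappa_0^{-1}|\ell(\e)|^2.$$
\end{proposition}

\begin{proof}
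Let $S=E-v\cdot P$, $\e\in C_c^\infty$ and $w=U+\tau e^{i\theta}\e$. As $\tau\to0$,
$$S(w)-S(U)=\tau^2Q(\e)+O(\tau^3),\qquad P(w)-P(U)=-2\tau\ell(\e)+O(\tau^2).$$
By Proposition \ref{P1}(2), $S(w)-S(U)\geq-C|P(w)-P(U)|^2$. Hence $Q+C_0|\ell|^2\geq0$ on $X$ for some $C_0$. Consider
$$\widetilde Q=Q+(C_0+1)|\ell|^2+\sum_{a=0}^2(\cdot,Z_a)^2.$$
If $\widetilde Q(\e)=0$, then $\ell(\e)=0$ and $\e$ minimizes $Q+C_0|\ell|^2$. So $Q(\e,\cdot)=0$, and Lemma \ref{L1} gives $\e=0$.

Thus $\widetilde Q$ is positive definite. It is also the sum of a coercive form and a weakly continuous one, so it is coercive. We apply this to $\e-i(\e,Z_0)V$, using $Q(iV,\cdot)=0$ and $\ell(iV)=\frac12\int\nabla\eta=0$.
\end{proof}

\section{Modulation argument}\label{S3}

\subsection{Approximate multi-soliton}
Let $t$ be large, and let $y_j(t)$ be $C^1$ functions with
\begin{equation}\label{pos}
|y_j-v_jt-x_j|\leq1.
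\end{equation}
Set $m_j=\dot y_j-v_j$ and $m=(m_j)_j$. An index $j$ on an object of Section \ref{S2} means that it is built from $U_{v_j}$ and centered at $y_j$. This defines $\theta_j,V_j,Y_j,\eta_j,q_j,\omega_j,Z_{j,a},\cL_j,Q_j$ and $\mathfrak q_j$. From now on, letters without an index refer to the multi-soliton:
\begin{gather*}
\Theta=\sum_j\theta_j,\quad A=\nabla\Theta,\quad V=\prod_jV_j,\quad W=e^{i\Theta}V,\quad\omega=\sum_j\omega_j,\\
\eta=|V|^2-1,\quad B_j=\prod_{k\neq j}V_k,\quad\Psi_j=B_jY_j,\quad q=|A|^2-\sum_jv_j\cdot\nabla\theta_j+\eta.
\end{gather*}
The interaction between the waves is
$$R=-2\sum_{j<k}Y_j\cdot Y_k\prod_{l\neq j,k}V_l+\Big(\eta-\sum_j\eta_j\Big)V.$$
Indeed, \eqref{TW} gives
\begin{equation}\label{res}
e^{-i\Theta}(i\partial_tW+\Delta W-\eta W)=-R-i\sum_jm_j\cdot\Psi_j.
\end{equation}
Since $|y_j-y_k|\gtrsim t$, we have $\omega_j\omega_k\lesssim\omega/t$ for $j\neq k$. Therefore
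\begin{equation}\label{Rb}
|R|+\Big|q-\sum_jq_j\Big|\lesssim\sum_{j\neq k}\omega_j^2\omega_k^2\lesssim t^{-2}\omega^2.
\end{equation}

The next lemma gains a power of $t$ in the force acting on each wave.

\begin{lemma}\label{L2}
For all $j,k$ and $a,b\in\{1,2\}$,
$$|(R,\Psi_{j,a})|\lesssim t^{-3},\qquad|(i\Psi_{j,a},\Psi_{k,b})|\lesssim t^{-2+}.$$
\end{lemma}

\begin{proof}
For a single wave, integration by parts gives
\begin{equation}\label{canc}
(iY_{j,a},Y_{j,b})=(i\partial_aU_j,\partial_bU_j)=0,\qquad(\eta_jV_j,Y_{j,a})=\frac14\int\partial_a(\eta_j^2)=0.
\end{equation}
The second claim follows from the first identity, since $\int\omega_j^2\omega_k^2\lesssim t^{-2+}$ for $j\neq k$.

For the first claim, fix a small $c>0$. By \eqref{Rb}, the region $|x-y_j|>ct$ contributes $O(t^{-4+})$. In the disk $|x-y_j|\leq ct$ we have $V_k=1+O(t^{-2})$ for $k\neq j$. Expanding $\nabla\theta_k$ and $\eta_k$ at $y_j$, we obtain
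$$R=-2iA_*\cdot Y_j+\eta_*\eta_jV_j+O(t^{-3}\omega_j),$$
where $A_*\in\R^2$ and $\eta_*\in\R$ are $O(t^{-2})$ and do not depend on $x$. By \eqref{canc}, the first two terms contribute $O(t^{-4})$. The last one contributes $O(t^{-3}\int\omega_j^3)$.
\end{proof}

\subsection{Geometrical decomposition}
For large $T$, let $u=u_T$ be the solution of \eqref{GP} with $u(T)=W_0(T)$. Translating the waves changes $W$ by an element of $H^k$ for every $k$. So we may write
\begin{equation}\label{dec}
u=e^{i\Theta}(V+\e),\qquad\e=f+ig\in H^2.
\end{equation}
At fixed $u$, we have $\nabla_{y_j}\e=\Psi_j+i\e\nabla\theta_j$. Also $(\Psi_{k,b},Z_{j,a})=\delta_{jk}\delta_{ab}+O(t^{-2})$ for $a,b\in\{1,2\}$. By the implicit function theorem, there are $C^1$ parameters $y_j(t)$ such that
\begin{equation}\label{orth}
(\e,Z_{j,1})=(\e,Z_{j,2})=0,\qquad y_j(T)=v_jT+x_j,\qquad\e(T)=0.
\end{equation}
They continue backward in time as long as $\|\e\|_{H^1}$ is small and the waves are far apart.

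Set $\zeta=|u|^2-|V|^2=2\re(\bar V\e)+|\e|^2$ and
$$\cH=\int|\nabla\e|^2+2A\cdot J+q|\e|^2+\frac12\zeta^2+2\re(R\bar\e).$$
Its differential in $\e$ is $\dd\cH[\varphi]=2(\cH',\varphi)$, with
$$\cH'=-\Delta\e-2iA\cdot\nabla\e-i(\dv A)\e+q\e+\zeta(V+\e)+R.$$
Inserting \eqref{dec} into \eqref{GP} and using \eqref{res}, we find
\begin{equation}\label{eq}
\partial_t\e=-i\cH'+\sum_jm_j\cdot(\Psi_j+i\e\nabla\theta_j).
\end{equation}

Fix $\alpha\in[3/2,2)$ and set $\lambda=\lambda(t)=t^{-\alpha}$. Thus
\begin{equation}\label{num}
t^{-2}\leq\lambda\leq t^{-3/2}.
\end{equation}
Until the end of Section \ref{S41}, we work on an interval $[T_*,T]$, with $T_*$ large, on which \eqref{pos} holds and
\begin{equation}\label{boot}
\|\nabla\e\|_2+\|f\|_2+t^{-1}\|\e\|_2\leq\lambda.
\end{equation}
The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
\|\e\|_p\lesssim t^{2/p}\lambda,\qquad2\leq p<\infty.
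\end{equation}
We use H\"older's inequality with $p$ large, and the fact that $V$ is real outside fixed disks around the $y_j$. This gives
\begin{equation}\label{wt}
\|\omega\e\|_2+\|\omega^2\e\|_1+\|\zeta\|_2\lesssim t^{0+}\lambda,\qquad\int\omega^2(|\e|^2+|\e|^3)\lesssim t^{0+}\lambda^2.
\end{equation}

Let $D_j$ be a disk of fixed radius centered at $y_j$, containing the supports of the $Z_{j,a}$ and the set where $V_j\neq|U_j|$. The local phase of $\e$ is $c_j=(\e,Z_{j,0})$. By \eqref{wt}, $|c_j|\lesssim t^{0+}\lambda$.

\begin{lemma}\label{L3}
We have
\begin{gather}
|m|\lesssim\sum_j\|\e-ic_jV_j\|_{H^1(D_j)}+t^{-2}\lesssim t^{0+}\lambda,\label{mod}\\
\Big|\frac{\dd}{\dd t}\|\e\|_2\Big|\lesssim\|\re(\bar V\e)\|_2+|m|+t^{-2}.\label{L2n}
\end{gather}
\end{lemma}

\begin{proof}
On $D_j$,
$$\cH'+iv_j\cdot\nabla\e=\cL_j\e+O\big(t^{-2}(1+|\e|+|\nabla\e|)+|\e|^2+|\e|^3\big).$$
Differentiating \eqref{orth} and using \eqref{eq}, we get
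$$m_{j,a}=-(\cL_j\e,iZ_{j,a})+O(t^{-2})+o(|m|).$$
Since $\cL_j(iV_j)=0$, we may replace $\e$ by $\e-ic_jV_j$ on the right. This proves \eqref{mod}.

Next, \eqref{eq} gives
$$\frac12\frac{\dd}{\dd t}\|\e\|_2^2=\Big(-i\zeta V-iR+\sum_jm_j\cdot\Psi_j,\e\Big).$$
Estimate \eqref{L2n} follows from $\|R\|_2\lesssim t^{-2}$ and $\|\e\|_4^2\lesssim t\lambda^2\leq t^{-2}$.
\end{proof}

\subsection{A velocity field}
Let $s=\max_j|v_j|\leq1/50$.

\begin{lemma}\label{L4}
There is a smooth field $b:\R^2\to\R^2$, with bounded derivatives, such that:
\begin{enumerate}
\item $b=v_j$ near $v_j$, for each $j$;
\item $\nabla b$ is symmetric, with eigenvalues at most $21/20$;
\item $\dv b$ has compact support, and $0\leq\dv b\leq41/20$;
\item $|b(\xi)|\leq3s$ and $|(\xi\cdot\nabla)b(\xi)|\leq3s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,2s]$ and to $0$ on $[3s,\infty)$. Set
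$$\gamma_0(r)=\frac2{r^2}\int_0^r\chi(\tau)\tau\,\dd\tau,\qquad b_0(\xi)=\gamma_0(|\xi|)\xi.$$
Then $\chi\leq\gamma_0\leq\min(1,9s^2/r^2)$. The radial and tangential eigenvalues of $\nabla b_0$ are $2\chi-\gamma_0$ and $\gamma_0$. So $b_0$ satisfies (2)--(4), and $b_0(\xi)=\xi$ for $|\xi|\leq2s$.

Take disjoint disks of radius $\rho\leq s$ centered at the $v_j$. In the $j$-th disk, replace $b_0$ by $v_j+\gamma(|\xi-v_j|)(\xi-v_j)$. Here $\gamma=0$ near $0$, $\gamma=1$ near $\rho$, and $0\leq r\gamma'\leq1/20$. Such a function exists because $\int_0\dd r/r$ diverges. The new eigenvalues are $\gamma$ and $\gamma+r\gamma'$, and (1)--(4) follow.
\end{proof}

We define
$$\beta(t,x)=b(x/t),\qquad h=\dv\beta,\qquad\cD=\partial_t+\beta\cdot\nabla,\qquad\Lambda=\beta\cdot\nabla+\tfrac12h.$$
For some $c>0$, we have $\beta=v_j$ on $|x-y_j|\leq ct$. Also $|\nabla^k\beta|\lesssim t^{-k}$ and $|\partial_th|\lesssim t^{-2}$.

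On a function of $x-y_j$, the operator $\cD$ acts as $(\beta-v_j-m_j)\cdot\nabla$. Moreover $|\beta-v_j-m_j|\,\omega_j\lesssim1/t$. Hence \eqref{decay}, \eqref{Rb} and \eqref{mod} give
\begin{equation}\label{Db}
\begin{gathered}
|\cD A|+|A||\nabla\beta|+\sum_j|\cD V_j|\lesssim t^{0+}\lambda\,\omega,\\
|\cD q|\lesssim t^{-3/2+}\omega^2,\qquad|\cD R|+|hR|\lesssim t^{-3}\omega^2.
\end{gathered}
\end{equation}

\subsection{Control of the momenta}
Let
$$\cG=\cH-\int\beta\cdot J,\qquad\text{so that}\qquad\dd\cG[\varphi]=2(\cH'+i\Lambda\e,\varphi).$$

\begin{proposition}\label{P3}
For all $j$ and $a\in\{1,2\}$,
\begin{equation}\label{dG}
|\dd\cG[\Psi_{j,a}]|+|\dd\cG[i\e\partial_a\theta_j]|\lesssim t^{-3+}.
\end{equation}
Moreover, $\ell_j=(i\Psi_j,\e)$ satisfies $|\ell_j|\lesssim t^{-2+}$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} The tail of a wave. Set
$$T_j=iB_j(\beta-v_j)\cdot\nabla Y_j+\tfrac i2h\Psi_j.$$
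This function is supported in $|x-y_j|\geq ct$. By \eqref{decay},
$$T_j=-(\beta-v_j)\cdot\nabla\nabla\theta_j-\tfrac12h\nabla\theta_j+O(t^{-2}\omega^2).$$
The first two terms are real, so they pair only with $f$. Their $L^2$ norm is $O(t^{-2})$. With \eqref{wt}, we obtain
\begin{equation}\label{Tj}
|(T_j,\e)|\lesssim t^{-2+}\lambda.
\end{equation}

\textbf{Step 2:} Proof of \eqref{dG}. We have
$$\cH'+i\Lambda\e=R+\cL\e+|\e|^2V+\zeta\e,$$
where $\cL$ is the symmetric operator
$$\cL\e=-\Delta\e-2iA\cdot\nabla\e-i(\dv A)\e+i\Lambda\e+q\e+2\re(\bar V\e)V.$$
Compare $\cL(B_jY_j)$ with $B_j\cL_jY_j=0$. Apart from $T_j$, every term of the difference is bounded by $\omega_j^2\sum_{k\neq j}\omega_k^2$. Thus $\cL\Psi_j=T_j+O(t^{-2}\omega^2)$. Lemma \ref{L2}, \eqref{Tj} and \eqref{wt} give
$$|\dd\cG[\Psi_{j,a}]|\lesssim t^{-3}+t^{-2+}\lambda+t^{0+}\lambda^2\lesssim t^{-3+}.$$

Now let $\sigma=\partial_a\theta_j$. In the direction $i\sigma\e$, the variations of $|\nabla\e|^2$, $J$, $|\e|^2$ and $\zeta$ are respectively
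$$2\nabla\sigma\cdot J,\qquad|\e|^2\nabla\sigma,\qquad0,\qquad2\sigma\re(i\bar V\e).$$
By \eqref{wt} and \eqref{Rb}, $|\dd\cG[i\sigma\e]|\lesssim t^{0+}\lambda^2+t^{-2+}\lambda\lesssim t^{-3+}$.

\textbf{Step 3:} Estimate of $\ell_j$. By \eqref{eq} and the symmetry of $i\Lambda$,
$$\dot\ell_j=-\tfrac12\dd\cG[\Psi_j]+\big(i(\partial_t+\Lambda)\Psi_j,\e\big)+\sum_k\big(i\Psi_j,\,m_k\cdot(\Psi_k+i\e\nabla\theta_k)\big).$$
By \eqref{mod} and \eqref{Db}, $i(\partial_t+\Lambda)\Psi_j=T_j+O(t^{0+}\lambda\omega^2)$. So \eqref{dG}, \eqref{Tj}, \eqref{wt} and Lemma \ref{L2} give $|\dot\ell_j|\lesssim t^{-3+}$. We integrate from $T$, where $\ell_j=0$.
\end{proof}

\section{Existence of multi-solitons}\label{S4}

\subsection{Uniform backward estimate}\label{S41}

\begin{proposition}\label{P4}
For each $\alpha\in[3/2,2)$ there is $t_0=t_0(\alpha)$ with the following property. For every $T>t_0$, the decomposition \eqref{dec}--\eqref{orth} of $u_T$ exists on $[t_0,T]$. On this interval, \eqref{boot} holds and $|y_j-v_jt-x_j|\leq t^{1-\alpha}$.
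\end{proposition}

Fix an even function $k\in C_c^\infty(\R^2)$ with $k\geq0$ and $\int k=1$, and set $K=k*k$. After dilating $k$, we may assume $\|\Delta K\|_1\leq1/20$. Note that
\begin{equation}\label{moll}
\|g-K*g\|_2\lesssim\|\nabla g\|_2\leq\lambda.
\end{equation}
Our energy functional is
$$\cF=\cG+\int hf\,(K*g).$$
By \eqref{ibp}, the added term replaces $J$ by the hydrodynamic density $2f\nabla g$ at low frequencies.

We measure $\e$ up to its local phases. Set $\e'=\e-i\sum_jc_j(V_j-1)$ and
$$\cN^2=\int e(\e')+\sum_j\|\e-ic_jV_j\|_{H^1(D_j)}^2.$$
Let $\Omega(r)=\{x:|x-y_j|\geq r\text{ for all }j\}$ and $\Omega_*=\Omega(t^{3/4})$. For large $t$, the set $\Omega_*$ contains ${\rm supp}\,\nabla\beta+{\rm supp}\,K$.

\subsubsection{Coercivity of the functional}

\begin{proposition}\label{P5}
There is $\kappa_1>0$ such that, on $[T_*,T]$,
$$\cF\geq\kappa_1\cN^2+\frac9{10}\int_{\Omega_*}e(\e)-O(t^{-2+}\lambda).$$
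\end{proposition}

\begin{proof}
\textbf{Step 1:} Reduction to a quadratic form. The linear term of $\cF$ is $O(t^{-2+}\lambda)$, by \eqref{Rb} and \eqref{wt}. The cubic and quartic terms are $O(t^{1+}\lambda^3+t^2\lambda^4)$, by \eqref{GN}. Using \eqref{ibp}, \eqref{moll} and \eqref{num}, we obtain
\begin{align*}
\cF={}&\int|\nabla\e|^2+2f(2A-\beta)\cdot\nabla g+2(\dv A)fg+q|\e|^2+2\re(\bar V\e)^2\\
&+O(t^{-2+}\lambda).
\end{align*}

\textbf{Step 2:} Localization. There are about $\log t$ dyadic radii between $t^{1/2}$ and $t^{3/4}/2$. We choose one of them, $r$, such that the annuli $\Gamma_j=\{r<|x-y_j|<2r\}$ satisfy
\begin{equation}\label{pig}
\sum_j\int_{\Gamma_j}e(\e)\lesssim\frac1{\log t}\int_{\Omega(\sqrt t)}e(\e).
\end{equation}
On $|x-y_j|<r$ we replace the integrand of Step 1 by $\mathfrak q_j(\e)$, see \eqref{dens}. On $\Omega(r)$ we replace it by $e(\e)-2f\beta\cdot\nabla g$. By \eqref{decay}, \eqref{Rb} and \eqref{wt}, the total error is $O(t^{-1+}\lambda^2)$.

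Let $\bar g_j$ be the mean of $g$ on $\Gamma_j$. By \eqref{GN}, $|\bar g_j|\lesssim t^{0+}\lambda$. Let $\chi_j$ equal $1$ on $|x-y_j|\leq r$ and $0$ on $|x-y_j|\geq2r$, with $|\nabla\chi_j|\lesssim1/r$. Set
$$\e_j=\chi_j\e+i(1-\chi_j)\bar g_j\in X.$$
Poincar\'e's inequality on $\Gamma_j$ and \eqref{decay} give
$$\int_{|x-y_j|>r}|\mathfrak q_j(\e_j)|\lesssim\int_{\Gamma_j}e(\e)+t^{-1+}\lambda^2.$$
Let $I=\int_{\Omega(r)}e(\e)$. Since $|\beta|/\sqrt2\leq1/20$, \eqref{ibp} and \eqref{pig} yield
\begin{equation}\label{loc}
\cF\geq\sum_jQ_j(\e_j)+\frac{19}{20}I-\frac C{\log t}\int_{\Omega(\sqrt t)}e(\e)-O(t^{-2+}\lambda).
\end{equation}

\textbf{Step 3:} Conclusion. Outside $D_j$ we have $|\re(iY_j)|\lesssim\omega_j^2$ and $|\im(iY_j)|\lesssim\omega_j^3$. Also $|\Psi_j-Y_j|\lesssim t^{-2}\omega^2$. Hence
$$|(iY_j,\e_j)-\ell_j|\lesssim r^{-1}t^{0+}\lambda,$$
and Proposition \ref{P3} gives $|(iY_j,\e_j)|^2\lesssim t^{-2+}\lambda$.

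Since $\e_j=\e$ on $D_j$, Proposition \ref{P2} applies. With $\Sigma=\sum_j\|\e_j-ic_jV_j\|_X^2$, the norms being centered at $y_j$, it gives
$$\sum_jQ_j(\e_j)\geq\kappa_0\Sigma-O(t^{-2+}\lambda).$$
Finally, $\e_j=\e$ on $|x-y_j|<r$, and $\|\nabla V_j\|_{L^2(|x-y_j|>\sqrt t)}\lesssim1/t$. Therefore
$$\int_{\Omega(\sqrt t)}e(\e)+\cN^2\lesssim\Sigma+I+t^{-2+}\lambda^2.$$
For large $t$, the term with $1/\log t$ in \eqref{loc} is thus absorbed. The result follows because $\Omega_*\subset\Omega(r)$.
\end{proof}

\subsubsection{A monotonicity formula}

\begin{proposition}\label{P6}
On $[T_*,T]$,
$$\frac{\dd\cF}{\dd t}\geq-\frac9{4t}\int_{\Omega_*}e(\e)-O(t^{-3+}\lambda).$$
\end{proposition}

\begin{proof}
We call a quantity \emph{negligible} if it is $O(t^{-3+}\lambda)$. By \eqref{num}, this includes $t^{0+}\lambda^3$ and $t^{-3/2+}\lambda^2$. The computations are justified because $\e\in C_tH^2\cap C^1_tL^2$.

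\textbf{Step 1:} Derivative of $\cG$. We have $\dd\cG[-i\cH']=-\dd\cH[\Lambda\e]$. The modulation terms of \eqref{eq} give a negligible contribution, by \eqref{mod} and \eqref{dG}. Up to negligible terms, therefore,
$$\dot\cG=\partial_t\cH-\int\partial_t\beta\cdot J-\dd\cH[\Lambda\e],$$
where $\partial_t$ acts on the coefficients of $\cH$.

In the direction $\Lambda\e$, the variations of $|\e|^2$, $J_a$ and $\zeta$ are respectively
\begin{gather*}
\dv(\beta|\e|^2),\qquad\dv(\beta J_a)+\partial_a\beta\cdot J,\\
\beta\cdot\nabla\zeta-2\re(\e\,\beta\cdot\nabla\bar V)+\tfrac12h(\zeta+|\e|^2).
\end{gather*}
Integrating by parts, we find
\begin{align*}
\partial_t\cH-\dd\cH[\Lambda\e]={}&-2\int\sum_{a,b}\partial_a\beta_b\re(\partial_a\bar\e\,\partial_b\e)+\frac12\int(\Delta h)|\e|^2\\
&+\int2(\cD A-A\cdot\nabla\beta)\cdot J+(\cD q)|\e|^2+2\zeta\re(\e\,\cD\bar V)\\
&-\frac12\int h\zeta|\e|^2+2\big(\cD R+\tfrac12hR,\e\big).
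\end{align*}
By \eqref{Db}, \eqref{GN} and \eqref{wt}, the second and third lines are negligible. So is $\int(\Delta h)f^2$. Using \eqref{ibp}, we obtain, up to negligible terms,
\begin{equation}\label{dotG}
\begin{aligned}
\dot\cG={}&-2\int\sum_{a,b}\partial_a\beta_b\re(\partial_a\bar\e\,\partial_b\e)-2\int f\,\partial_t\beta\cdot\nabla g\\
&-\int g\,\nabla h\cdot\nabla g-\int(\partial_th)fg.
\end{aligned}
\end{equation}
The last two integrals can be as large as $\lambda^2/t$, with constants that we do not control. They will be cancelled by the second part of $\cF$.

\textbf{Step 2:} Derivative of the correction. The set ${\rm supp}\,h+{\rm supp}\,K$ has area $O(t^2)$. On this set, $V$ is real and $\omega\lesssim1/t$. There \eqref{eq} reads
$$\partial_tf=-\Delta g+\zeta g+r_1,\qquad\partial_tg=\Delta f-2f+r_2,$$
with
\begin{align*}
|r_1|&\lesssim t^{-2}(|\nabla\e|+|f|)+t^{-3}|g|+t^{-4},\\
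|r_2|&\lesssim t^{-2}(|\nabla\e|+|f|)+t^{-3}|g|+t^{-4}+t^{-2}|m|+|\e|^2+|\e|^3.
\end{align*}
In $L^2$ of this set, $\|r_1\|\lesssim t^{-3}$ and $\|r_2\|\lesssim t^{-2}$. Moreover,
$$\|h\,K*g\|_2\lesssim\lambda,\qquad\|K*(hf)\|_2\lesssim\lambda/t,\qquad\int|h\,\zeta g\,K*g|\lesssim t^{0+}\lambda^3.$$
So the contributions of $r_1$, $r_2$ and $\zeta g$ are negligible. Up to negligible terms,
\begin{equation}\label{dotC}
\begin{aligned}
\frac{\dd}{\dd t}\int hf\,(K*g)={}&\int h\,\nabla g\cdot(K*\nabla g)-\int hf\,\big((2K-\Delta K)*f\big)\\
&+\int(K*g)\,\nabla h\cdot\nabla g+\int(\partial_th)f\,(K*g).
\end{aligned}
\end{equation}

\textbf{Step 3:} Conclusion. By \eqref{moll}, the second lines of \eqref{dotG} and \eqref{dotC} add up to $O(t^{-2}\lambda^2)$, which is negligible. We estimate the four remaining terms with Lemma \ref{L4}.

Since $h\geq0$ and $|\nabla h|\lesssim t^{-2}$,
$$\int h\,\nabla g\cdot(K*\nabla g)=\int h\,|k*\nabla g|^2+O(t^{-2}\lambda^2)\geq-O(t^{-2}\lambda^2).$$
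Young's inequality gives
$$\Big|\int hf\,\big((2K-\Delta K)*f\big)\Big|\leq\frac1t\Big(\frac{41}{20}\Big)^2\int_{\Omega_*}f^2.$$
The first term of \eqref{dotG} is at least $-\frac{21}{10t}\int_{\Omega_*}|\nabla\e|^2$. Since $|\partial_t\beta|\leq3s/t$, its second term is at least $-\frac1{20t}\int_{\Omega_*}e(\e)$, by \eqref{ibp}. The result follows from
$$\max\Big\{\frac{21}{10},\ \frac12\Big(\frac{41}{20}\Big)^2\Big\}+\frac1{20}<\frac94.\qedhere$$
\end{proof}

\subsubsection{End of the proof of Proposition \ref{P4}}
Propositions \ref{P5} and \ref{P6} give
$$\dot\cF\geq-\frac5{2t}\cF-O(t^{-3-\alpha+}),\qquad\text{that is,}\qquad\frac{\dd}{\dd t}\big(t^{5/2}\cF\big)\geq-O(t^{-1/2-\alpha+}).$$
The right-hand side is integrable at infinity, and $\cF(T)=0$. Hence $\cF\leq O(t^{-2-\alpha+})$. Since $\alpha<2$, we can fix $\alpha'\in(\alpha,1+\alpha/2)$. Proposition \ref{P5} then gives
$$\cN\lesssim t^{-\alpha'}.$$

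Outside the disks $D_j$ we have $\re(\bar V\e)=V\re\e'$. On $D_j$ we have $\re(\bar V\e)=B_j\re\big(\bar V_j(\e-ic_jV_j)\big)$. Thus $\|\re(\bar V\e)\|_2\lesssim\cN$. Lemma \ref{L3} now yields $|m|\lesssim t^{-\alpha'}$ and, after integration from $T$,
\begin{equation}\label{imp1}
\|\e\|_2+\sum_j|y_j-v_jt-x_j|\lesssim t^{1-\alpha'}.
\end{equation}

It remains to bound the local phases. Since $|c_j|\lesssim\|\e\|_2$, we have $\|\e'\|_2\lesssim t^{1-\alpha'}$. Also $\|\nabla\e'\|_2\leq\cN$. Hence $\|\e'\|_p\lesssim t^{2/p-\alpha'}$ for $2\leq p<\infty$. On $D_j$,
$$ic_j=\e'-(\e-ic_jV_j)+O\Big(t^{-2}\sum_k|c_k|\Big).$$
So $|c_j|\lesssim t^{-\alpha'+}$, and
\begin{equation}\label{imp2}
\|\nabla\e\|_2+\|f\|_2\lesssim\cN+\sum_j|c_j|\lesssim t^{-\alpha'+}.
\end{equation}

Since $\alpha'>\alpha$, the bounds \eqref{imp1} and \eqref{imp2} strictly improve \eqref{pos} and \eqref{boot} for $t\geq t_0$, where $t_0$ does not depend on $T$. Proposition \ref{P4} follows by continuity. \qed

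\subsection{Construction of the multi-soliton}
Let $W_T$ be the modulated product associated with $u_T$. Proposition \ref{P4} and \eqref{wt} give, for $t_0(\alpha)\leq t\leq T$,
\begin{equation}\label{unif}
\begin{gathered}
\|u_T-W_0\|_{H^1}\lesssim t^{1-\alpha},\\
\|\nabla(u_T-W_T)\|_2+\big\||u_T|^2-|W_T|^2\big\|_2\lesssim t^{-\alpha+}.
\end{gathered}
\end{equation}
The solutions $u_T$ and their parameters do not depend on $\alpha$.

Let $t_1=t_0(3/2)$. On compact subintervals of $[t_1,\infty)$, the functions $u_T-W_0$ are bounded in $H^1$, and their time derivatives are bounded in $H^{-1}$. The parameters $y_j$ are uniformly Lipschitz, by \eqref{mod}. Along a sequence $T\to\infty$, the parameters therefore converge locally uniformly. Along the same sequence, $u_T-W_0$ converges in $C_{\rm loc}([t_1,\infty),L^2_{\rm loc})$, and weakly in $H^1$ at each time.

The limit $u$ solves \eqref{GP}, and $u-W_0\in L^\infty([t_1,\infty),H^1)$. Solutions are unique in this class. Indeed, the nonlinearity satisfies
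$$\big|(|a|^2-1)a-(|a'|^2-1)a'\big|\lesssim(1+|a-W_0|^2+|a'-W_0|^2)\,|a-a'|,$$
so the Strichartz argument for the cubic equation in $H^1(\R^2)$ applies \cite[Section 4.2]{Ca}. Hence $u$ is the global solution in $W_0+C(\R,H^1)$ with datum $u(t_1)$.

For every $\alpha\in[3/2,2)$, the bounds \eqref{unif} pass to the limit by weak lower semicontinuity, and so does the bound on $y_j$. Taking $\alpha>2-\delta$ gives \eqref{main1} and \eqref{main2}. This proves Theorem \ref{MT}. \qed

\begin{thebibliography}{99}

\bibitem{Be} J. Berthoumieu, \emph{Construction of a multi-soliton-like solutions for non-integrable Schr\"odinger equations with non-trivial far field}, arXiv:2603.29906.

\bibitem{BGS} F. B\'ethuel, P. Gravejat and J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation II}, Comm. Math. Phys. \textbf{285} (2009).

\bibitem{BGSm} F. B\'ethuel, P. Gravejat and D. Smets, \emph{Stability in the energy space for chains of solitons of the one-dimensional Gross--Pitaevskii equation}, Ann. Inst. Fourier \textbf{64} (2014).

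\bibitem{BJS} F. B\'ethuel, R. L. Jerrard and D. Smets, \emph{On the NLS dynamics for infinite energy vortex configurations on the plane}, Rev. Mat. Iberoam. \textbf{24} (2008).

\bibitem{BS} F. B\'ethuel and J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{70} (1999).

\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes \textbf{10}, 2003.

\bibitem{CM} D. Chiron and M. Mari\c s, \emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, Arch. Ration. Mech. Anal. \textbf{226} (2017).

\bibitem{CP1} D. Chiron and E. Pacherie, \emph{Smooth branch of travelling waves for the Gross--Pitaevskii equation in $\R^2$ for small speed}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{22} (2021).

\bibitem{CP2} D. Chiron and E. Pacherie, \emph{Coercivity for travelling waves in the Gross--Pitaevskii equation in $\R^2$ for small speed}, Publ. Mat. \textbf{67} (2023).

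\bibitem{CP3} D. Chiron and E. Pacherie, \emph{A uniqueness result for the two-vortex traveling wave in the nonlinear Schr\"odinger equation}, Anal. PDE \textbf{16} (2023).

\bibitem{CJ} J. Colliander and R. L. Jerrard, \emph{Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation}, Int. Math. Res. Not. (1998).

\bibitem{DDMP} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, \emph{Global in time vortex configurations for the 2D Euler equations}, preprint, 2023.

\bibitem{Ga} C. Gallo, \emph{The Cauchy problem for defocusing nonlinear Schr\"odinger equations with non-vanishing initial data at infinity}, Comm. Partial Differential Equations \textbf{33} (2008).

\bibitem{Ge} P. G\'erard, \emph{The Cauchy problem for the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006).

\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990).

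\bibitem{G1} P. Gravejat, \emph{Decay for travelling waves in the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004).

\bibitem{G2} P. Gravejat, \emph{Asymptotics for the travelling waves in the Gross--Pitaevskii equation}, Asymptot. Anal. \textbf{45} (2005).

\bibitem{GLQW} C. Gui, S. Lai, G. Qin and J. Wei, \emph{Planar Gross--Pitaevskii traveling waves at every subsonic speed}, arXiv:2609.08906.

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Global dispersive solutions for the Gross--Pitaevskii equation in two and three dimensions}, Ann. Henri Poincar\'e \textbf{8} (2007).

\bibitem{JR} C. A. Jones and P. H. Roberts, \emph{Motions in a Bose condensate IV. Axisymmetric solitary waves}, J. Phys. A \textbf{15} (1982).

\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. \textbf{62} (2009).

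\bibitem{LW} Y. Lan and Z. Wang, \emph{Strongly interacting multi-solitons for generalized Benjamin--Ono equations}, arXiv preprint, April 2022.

\bibitem{LiW} Y. Liu and J. Wei, \emph{Multivortex traveling waves for the Gross--Pitaevskii equation and the Adler--Moser polynomials}, SIAM J. Math. Anal. \textbf{52} (2020).

\bibitem{Ma} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. \textbf{127} (2005).

\bibitem{MM} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. \textbf{222} (2016).

\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990).

\end{thebibliography}

\end{document}
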